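\documentclass[11pt]{article}
\usepackage[margin=1in,a4paper]{geometry}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\newcommand{\E}{\mathbf E}
\newcommand{\A}{\mathcal A}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\Ad}{\mathrm{Ad}}
\renewcommand{\theenumi}{\roman{enumi}}
\renewcommand{\labelenumi}{\upshape(\theenumi)}

\title{Dimension-free Schauder estimates and their applications on infinite dimensional compact groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\vspace{-3em}

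\begin{abstract}
Let $-L=\sum X_i^2$ generate a symmetric central Gaussian semigroup $(\mu_t)_{t>0}$ on a compact connected group. We develop a Schauder theory for uniformly elliptic operators $\sum a_{ij}(x)X_iX_j$ whose coefficient matrix is $\theta$-H\"older in operator norm. If $\log\mu_t(e)=O(t^{-\lambda})$ and $\theta>\lambda/(1-\lambda)$, then H\"older data give classical solutions, with no loss in the exponent, and the operator determines a unique diffusion. For $\theta<\lambda$ the diffusion need not be unique. The main tool is a Schauder estimate with variable coefficients, on $\mathbb R^n$ and on compact Lie groups, whose constant does not depend on the dimension. The same method proves uniqueness in law for the stochastic heat equation on the circle whenever the noise coefficient is bounded, nondegenerate and H\"older continuous of some positive order.
\end{abstract}

\tableofcontents

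\section{Introduction}

Let $\A=\sum a_{ij}(x)\partial_i\partial_j$ be uniformly elliptic on $\mathbb R^n$, with H\"older coefficients. Schauder's theorem says that the second derivatives of $u$ are H\"older continuous as soon as $\A u$ is. The usual proof has two steps. One treats the Laplacian, and then one freezes the coefficients at a point.

Following the program of \cite{Ben}, Bendikov, Chen and Saloff-Coste \cite{BCS} took the first step on infinite dimensional compact groups. They treat bi-invariant Laplacians, using Riesz transforms and accepting a loss in the H\"older exponent. The present paper takes the second step. Freezing is badly suited to it. In time $t$ a diffusion in dimension $n$ travels a distance $\sqrt{nt}$, so the coefficients are not almost constant along its path, uniformly in $n$, on any interval of time.

The torus $\mathbb T^\infty$ already shows the picture. Take $X_i=i^{1/(2\lambda)}\partial_i$ and let $d$ be the intrinsic distance of $L=-\sum X_i^2$. Consider
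\[
\A=\sum_{i,j}a_{ij}(x)X_iX_j,\qquad a(x)\ge\eta I,\qquad \|a(x)-a(y)\|_{\op}\le K\,d(x,y)^\theta .
\]
We show that for $\lambda/(1-\lambda)<\theta<1$ and every $\theta$-H\"older function $f$, the equation $u-\A u=f$ has a unique classical solution. The series defining $\A u$ converges uniformly, and the whole matrix $(X_iX_ju)$ is $\theta$-H\"older in Hilbert--Schmidt norm. The Poisson equation $\A u=f$ is solvable under one linear condition on $f$, and $\A$ generates a unique diffusion. No smallness or structure is required of $a$.

These results hold on every compact connected metrizable group under the heat kernel condition $(\mathrm{CK}\lambda)$ of \cite{BCS} (Theorem \ref{thm:main}). If $(\mathrm{CK}\lambda)$ holds for all $\lambda>0$, as it does for $X_i=2^{i/2}\partial_i$, then every $\theta\in(0,1)$ is allowed. Constant matrices $a$ give all left-invariant Laplacians whose Dirichlet form is comparable to that of $L$. This class, studied in \cite{HS}, is not covered by the methods of \cite{BCS}. Some relation between $\theta$ and $\lambda$ is necessary. For $\theta<\lambda$ we construct an operator with two different diffusions issued from every point (Theorem \ref{thm:counter}). We leave open the range $\lambda\le\theta\le\lambda/(1-\lambda)$. Our results are global, and we do not treat local distribution solutions.

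Behind these statements is a finite dimensional one. If $a\ge\eta I$ on $\mathbb R^n$ and $\|a(x)-a(y)\|_{\HS}\le K|x-y|^\theta$, then
\[
\sup\|D^2u\|_{\HS}+[D^2u]_{\theta,\HS}\le C(\theta,\eta,K)\big(\|\A u\|_{\theta}+\|u\|_\infty\big),
\]
with a constant that does not depend on $n$ (Theorem \ref{thm:schauder}). Estimates of this type are known when the coefficients do not depend on $x$ \cite{PZ,KP}, and for first derivatives \cite{PW}. The infinite dimensional results for variable coefficients that we know of, such as \cite{CD,ABGP}, are obtained by perturbation and assume trace class oscillations or a nearly diagonal structure.

The method also applies to the stochastic heat equation $\partial_tZ=\partial_y^2Z+\sigma(Z)\dot W$, driven by space-time white noise. Mytnik and Perkins \cite{MP} proved pathwise uniqueness when $\sigma$ is H\"older of order greater than $3/4$. Below $3/4$ uniqueness can fail if $\sigma$ vanishes somewhere \cite{MMP}. For $\sigma$ bounded away from zero, Bass and Perkins \cite{BP} obtained uniqueness in law with $\sigma(Z)$ replaced by certain more regular functionals of $Z$. To our knowledge, the results for $\sigma(Z)$ itself, such as \cite{Han}, all require the H\"older exponent to exceed a fixed positive threshold. Theorem \ref{thm:SHE} gives uniqueness in law for every positive exponent.

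The proofs rest on three ideas. First, we split off a small independent Brownian motion from the noise and condition on its path. Conditioning of this kind is familiar for coefficients that depend only on time \cite{KP}. Here it exhibits the solution as the Brownian average of a nonlinear path functional, which is H\"older continuous for a time-integrated distance. Second, we show that such averages are as smooth as the averages of additive functionals $\int f(B_s)\,ds$. To do so we move the weights in the Bismut--Elworthy--Li formula \cite{EL} towards time zero, one dyadic interval at a time. Each move costs only the effect of a perturbation of the path in a single direction, which is why the dimension does not appear. Third, the conditioning uses up some ellipticity, and an iteration in the style of \cite{GG} absorbs this loss.

\section{The setting}

We use the framework of \cite{BCS}. Let $G$ be a compact connected metrizable group with identity $e$ and normalized Haar measure $\nu$. It is the projective limit of a sequence of Lie groups $G_\alpha$, with projections $\pi_\alpha$. The space $\mathcal B(G)$ consists of the lifts to $G$ of smooth functions on the groups $G_\alpha$.

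Let $(\mu_t)_{t>0}$ be a symmetric, central, non-degenerate Gaussian convolution semigroup with generator $-L$. By \cite[Theorem 2.4]{BSC02}, $-L=\sum_{i\in I}X_i^2$, where the $X_i$ are left-invariant vector fields whose nonzero projections to any given $G_\alpha$ form a basis of its Lie algebra. Declaring this basis orthonormal gives a bi-invariant metric on $G_\alpha$, with distance $d_\alpha$. The intrinsic distance of $L$ is $d(x,y)=\sup_\alpha d_\alpha(\pi_\alpha x,\pi_\alpha y)$. Geodesics of $G_\alpha$ are translates of one-parameter subgroups, and they lift to $G$ without increase of length. Hence a function on $G_\alpha$ and its lift have the same H\"older seminorms.

\begin{defn}
Property $(\mathrm{CK}\lambda)$ holds if $\mu_t$ has a continuous density for all $t>0$ and $\sup_{0<t<1}t^\lambda\log\mu_t(e)<\infty$.
\end{defn}

\begin{thm}[\cite{BSC00}]
Assume $(\mathrm{CK}\lambda)$ with $0<\lambda<1$. Then $d$ is continuous and defines the topology of $G$, and
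$\mu_t(x)\le\exp\big(Ct^{-\lambda}-d(e,x)^2/(Ct)\big)$ for $0<t<1$.
\end{thm}

Integrating separately over the regions where $d(e,x)^2$ is smaller and larger than $2C^2t^{1-\lambda}$, we get
\begin{equation}\label{eq:moment}
\int_G d(e,x)^2\,d\mu_t(x)\le C't^{1-\lambda},\qquad 0<t<1 .
\end{equation}

Write $Du=(X_iu)_i$, $D^2u=(X_iX_ju)_{i,j}$ and $a:H=\sum a_{ij}H_{ij}$. The operator, Hilbert--Schmidt and trace norms are denoted by $\|\cdot\|_{\op}$, $\|\cdot\|_{\HS}$ and $\|\cdot\|_{\tr}$. We set $[f]_\theta=\sup|f(x)-f(y)|/d(x,y)^\theta$ and $\|f\|_\theta=\|f\|_\infty+[f]_\theta$. For matrix valued functions, a second subscript indicates the matrix norm. Throughout, $0<\theta<1$. Taylor's formula along geodesics gives
\begin{equation}\label{eq:interp}
\|Du\|_\infty+[u]_\theta\le\varepsilon\sup\|D^2u\|_{\op}+C_\varepsilon\|u\|_\infty\qquad(\varepsilon>0).
\end{equation}

\begin{defn}
The space $\mathcal C_L^2$ of classical solutions is the completion of $\mathcal B(G)$ for the norm $\|u\|_\infty+\|Du\|_\infty+\sup\|D^2u\|_{\tr}$.
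\end{defn}

For $u\in\mathcal C^2_L$, the map $D^2u$ is continuous from the compact space $G$ to the trace class. Let $a$ be a continuous map from $G$ to the bounded symmetric operators on $\ell^2(I)$, and put $\A u=a:D^2u$. Then the partial sums $\sum_{i,j\in F}a_{ij}X_iX_ju$ converge uniformly to $\A u$ as the finite set $F$ increases to $I$.

\section{Brownian averages of path functionals}\label{sec:paths}

In this section and the next, $G$ is finite dimensional. It is either $\mathbb R^n$ or a compact connected Lie group with a bi-invariant metric. We identify its Lie algebra with $\mathbb R^n$ by an orthonormal basis $(X_i)$. Constants do not depend on $G$ unless we say so.

\subsection{Derivative formulas}

Let $W$ be a standard Brownian motion in $\mathbb R^n$, and let $B$ solve $dB=\sum X_i(B)\circ dW^i$ with $B_0=z$. We write $\E_z$ for expectation and $P_t$ for the semigroup of $B$, which is generated by $\frac12\sum X_i^2$. By bi-invariance, $P_t$ commutes with each $X_i$. It\^o's formula for $P_{t-s}g(B_s)$ therefore gives, for bounded $g$ and any interval $J\subset[0,t]$,
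\begin{equation}\label{eq:bismut}
DP_tg(z)=\frac1{|J|}\,\E_z\Big[g(B_t)\int_JdW\Big].
\end{equation}
For $m\ge0$ put
\[
r_m=2^{-m},\qquad J_m=[r_{m+1},r_m],\qquad \xi_m=\frac1{|J_m|}\int_{J_m}dW .
\]
Applying \eqref{eq:bismut} twice, we find
\begin{equation}\label{eq:bismut2}
D^2P_tg(z)=\E_z[g(B_t)\,\xi_{m+1}\otimes\xi_m],\qquad t\ge r_m .
\end{equation}
The $\xi_m$ are independent, so Bessel's inequality gives, for $j\le3$,
\begin{equation}\label{eq:bessel}
\big\|\E_z[\Psi\,\xi_{m+j-1}\otimes\dots\otimes\xi_m]\big\|_{\HS}\le Cr_m^{-j/2}\|\Psi\|_{L^2}.
\end{equation}
Finally, let $h\in\mathbb R^n$ and let $\psi$ be piecewise affine with $\psi(0)=0$. The path $B_s\exp(\psi(s)h)$ is driven by
\begin{equation}\label{eq:driver}
\int_0^s\Ad\big(\exp(-\psi(r)h)\big)\,dW_r+\psi(s)h .
\end{equation}
The operators $\Ad(\exp(-\psi(r)h))$ are rotations that fix $h$.

\begin{defn}
A functional $\Phi$ on $C([0,\infty);G)$ belongs to $\mathcal H_\theta(N)$ if $|\Phi|\le1$ and
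\[
|\Phi(\omega)-\Phi(\omega')|\le N\int_0^\infty d(\omega_s,\omega'_s)^\theta\,ds\qquad\text{for all }\omega,\omega' .
\]
For such $\Phi$ we set
\[
U(z)=\E_z\Phi(B),\qquad T^j_m(z)=\E_z[\Phi(B)\,\xi_{m+j-1}\otimes\dots\otimes\xi_m].
\]
\end{defn}

Let $\varkappa(r)=\sup_{t\le r}\E_e\,d(e,B_t)^\theta$. Note that $\varkappa(r)\le C_Gr^{\theta/2}$, where $C_G$ depends on $G$.

\begin{lem}\label{lem:decomp}
For every $m\ge0$,
\begin{equation}\label{eq:decomp}
U=P_{r_m}\bar g_m+\sum_{k\ge m}P_{r_{k+1}}g_k,\qquad \|\bar g_m\|_\infty\le1,\quad \|g_k\|_\infty\le Nr_k\varkappa(r_k).
\end{equation}
Moreover, $U$ is of class $C^2$ and $D^2U=\lim_mT_m^2$.
\end{lem}

\begin{proof}
Let $\Phi_m(\omega)=\Phi(\omega_{\,\cdot\vee r_m})$ and $U_m(z)=\E_z\Phi_m(B)$. Since $\Phi_m$ depends only on the path after time $r_m$, the Markov property gives $U_m=P_{r_m}\bar g_m$. In the same way $U_{k+1}-U_k=P_{r_{k+1}}g_k$, where $g_k$ is the conditional expectation of $\Phi_{k+1}-\Phi_k$ given $B_{r_{k+1}}$. The two paths being compared differ only on $[0,r_k]$, which gives the bound on $g_k$. As $U_m\to U$, we have \eqref{eq:decomp}.

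By \eqref{eq:bismut2} and \eqref{eq:bessel}, the second derivatives of the $k$-th term are $O(C_GNr_k^{\theta/2})$. So $U$ is $C^2$ and $D^2U_m\to D^2U$. Also $D^2U_m=\E_z[\Phi_m\,\xi_{m+1}\otimes\xi_m]$ and $\|\Phi-\Phi_m\|_{L^2}\le C_GNr_m^{1+\theta/2}$. Hence $D^2U_m-T_m^2\to0$ by \eqref{eq:bessel}.
\end{proof}

\subsection{Dimension-free bounds}

Let $\mathcal G_m$ be the $\sigma$-field generated by the increments of $W$ outside $J_{m+1}\cup J_m$.

\begin{lem}\label{lem:move}
If $\Phi\in\mathcal H_\theta(N)$, then almost surely
\[
\big|\E_z[\Phi(B)(\xi_{m+1}-\xi_m)\mid\mathcal G_m]\big|\le CNr_m^{(1+\theta)/2}.
\]
\end{lem}

\begin{proof}
Fix a unit vector $h$. Let $\psi$ be the continuous function that vanishes outside $J_{m+1}\cup J_m$, equals $1$ at $r_{m+1}$, and is affine on each of the two intervals. Then
\[
\zeta=\langle\xi_{m+1}-\xi_m,h\rangle=\int\dot\psi\,d\langle W,h\rangle
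\]
is Gaussian, independent of $\mathcal G_m$, with variance $\varsigma^2=6/r_m$.

Replace $B$ by $B\exp(\tau\psi h)$. By \eqref{eq:driver}, this adds $\tau\varsigma^2$ to $\zeta$ and preserves the part of $\langle W,h\rangle$ that is independent of $\zeta$. It applies deterministic rotations to the increments orthogonal to $h$, and it changes no increment outside $J_{m+1}\cup J_m$. It therefore carries the conditional law of $B$ given $\mathcal G_m$ and $\zeta=t$ to the conditional law given $\mathcal G_m$ and $\zeta=t+\tau\varsigma^2$. It changes $\Phi$ by at most $Nr_m|\tau|^\theta$. Thus $\varphi(t)=\E_z[\Phi\mid\mathcal G_m,\zeta=t]$ satisfies
\[
|\varphi(t)-\varphi(t')|\le Nr_m\varsigma^{-2\theta}|t-t'|^\theta .
\]
With $\zeta'$ an independent copy of $\zeta$, we obtain
\begin{equation}\label{eq:cov}
\big|\E_z[\Phi\zeta\mid\mathcal G_m]\big|=\tfrac12\big|\E[(\varphi(\zeta)-\varphi(\zeta'))(\zeta-\zeta')\mid\mathcal G_m]\big|\le CNr_m\varsigma^{1-\theta}.
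\end{equation}
Take the supremum over a countable dense set of $h$.
\end{proof}

\begin{prop}\label{prop:HS}
If $\Phi\in\mathcal H_\theta(N)$, then for every $m\ge0$,
\[
\sup\|D^2U\|_{\HS}\le C\big(Nr_m^{\theta/2}+r_m^{-1}\big),\qquad [D^2U]_{\theta,\HS}\le C(N+1).
\]
The constant $C$ depends only on $\theta$.
\end{prop}

\begin{proof}
\textbf{Step 1.} We claim that for $j=2,3$,
\begin{equation}\label{eq:incr}
\|T^j_{m+1}-T^j_m\|_{\HS}\le CNr_m^{1+(\theta-j)/2}.
\end{equation}
Pass from $T^j_m$ to $T^j_{m+1}$ by raising the indices one at a time, beginning with the largest. For $j=2$ this reads
\[
T^2_{m+1}-T^2_m=\E_z[\Phi\,(\xi_{m+2}-\xi_{m+1})\otimes\xi_m]+\E_z[\Phi\,\xi_{m+2}\otimes(\xi_{m+1}-\xi_m)].
\]
In each term one factor is a difference $\xi_{k+1}-\xi_k$, and the other factors are $\mathcal G_k$-measurable. Pair the term with a tensor of Hilbert--Schmidt norm one. The result is $\E_z[\Phi\langle\xi_{k+1}-\xi_k,V\rangle]$, where $V$ is the contraction of the tensor with the other factors. The vector $V$ is $\mathcal G_k$-measurable and $\E|V|^2\le Cr_m^{1-j}$. Lemma \ref{lem:move} now gives \eqref{eq:incr}.

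Summing \eqref{eq:incr}, and using \eqref{eq:bessel} and Lemma \ref{lem:decomp}, we get
\begin{equation}\label{eq:tails}
\|D^2U-T_m^2\|_{\HS}\le CNr_m^{\theta/2},\qquad \|T_m^3\|_{\HS}\le C(N+1)r_m^{(\theta-1)/2}.
\end{equation}
The first bound of the proposition follows from \eqref{eq:bessel} and \eqref{eq:tails}.

\textbf{Step 2.} For the second bound it suffices to compare points $z$ and $z'=z\exp h$ with $|h|=d(z,z')\le1$. Choose $m$ with $r_{m+1}<|h|^2\le r_m$. By \eqref{eq:tails}, we only need to compare $T_m^2(z)$ and $T_m^2(z')$.

Let $\phi$ be $0$ before $J_{m+2}$, $1$ after it, and affine on it. Put $B^\tau=B\exp(\tau\phi h)$, let $\xi_k^\tau$ be the weights formed from the driver of $B^\tau$, and set
\[
\Theta(\tau)=\E_z[\Phi(B^\tau)\,\xi^\tau_{m+1}\otimes\xi^\tau_m].
\]
Then $\Theta(0)=T_m^2(z)$. The process $B\exp h$ is a Brownian motion started at $z'$, and it agrees with $B^1$ after time $r_{m+2}$. Hence \eqref{eq:bessel} gives
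\[
\|\Theta(1)-T_m^2(z')\|_{\HS}\le CN|h|^\theta .
\]
By \eqref{eq:driver} and the Cameron--Martin theorem, the law of $B^\tau$ has density
\[
\exp\big(\tau\langle\xi_{m+2},h\rangle-\tau^2|h|^2/(2|J_{m+2}|)\big)
\]
with respect to that of $B$. Differentiating in $\tau$ and undoing the change of measure, we find
\[
\Theta'(\tau)=\E_z[\Phi(B^\tau)\,\langle\xi_{m+2},h\rangle\,\xi^\tau_{m+1}\otimes\xi^\tau_m].
\]
Here $\xi_k^\tau=\Ad(\exp(-\tau h))\xi_k$ for $k=m,m+1$. Up to this rotation, $\Theta'(\tau)$ is the contraction with $h$ of the tensor $T_m^3$ of the functional $\omega\mapsto\Phi(\omega\exp(\tau\phi h))$. That functional is again in $\mathcal H_\theta(N)$. So by \eqref{eq:tails},
\[
\|\Theta'(\tau)\|_{\HS}\le C(N+1)|h|r_m^{(\theta-1)/2}\le C(N+1)|h|^\theta .\qedhere
\]
\end{proof}

\subsection{Trace class bounds}

Suppose now that our Lie group is a quotient $G_\alpha$ of a group on which $L$ satisfies $(\mathrm{CK}\lambda)$ with $0<\lambda<1$. Constants may depend on $L$, but not on $\alpha$. Put
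\[
\beta=\tfrac12\big(\theta(1-\lambda)-\lambda\big).
\]

\begin{prop}\label{prop:trace}
For bounded $g$ and $0<t\le1$,
\begin{equation}\label{eq:trace}
\sup\|D^2P_tg\|_{\tr}\le Ct^{-1-\lambda/2}\|g\|_\infty .
\end{equation}
If $\beta>0$ and $\Phi\in\mathcal H_\theta(N)$, then $\sup\|D^2U\|_{\tr}\le C(Nr_m^\beta+r_m^{-2})$ for all $m\ge0$.
\end{prop}

\begin{proof}
Let $p_t$ be the density of $B_t$ when $B_0=e$. Put $S_t=\E_e[W_t/t\mid B_t]$ and $F_t=\E[S_t\otimes S_t]$. Then $F_t\le t^{-1}I$. By \eqref{eq:bismut}, $-S_t$ is the gradient of $\log p_t$ at $B_t$ in the right-invariant frame, so $\tr F_t$ is the Fisher information of $p_t$. This quantity decreases under convolution, and it equals $-2\frac d{dt}\int p_t\log p_t$. The entropy is nonnegative. Hence
\[
\tfrac t4\,\tr F_t\le\int p_{t/2}\log p_{t/2}\le\log\sup p_{t/2}\le Ct^{-\lambda}.
\]
The last step holds because $p_t$ is an average of the density $\mu_{t/2}$, which is largest at $e$.

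Let $(B_t',S_t')$ be an independent copy of $(B_t,S_t)$. Since $X_iX_jP_{2t}=X_iP_tX_jP_t$,
\[
D^2P_{2t}g(z)=\E[g(zB_tB_t')\,S_t\otimes S_t'].
\]
For a matrix $M$ with $\|M\|_{\op}\le1$ we have
\[
\E\langle S_t,MS_t'\rangle^2=\tr(M^TF_tMF_t)\le t^{-1}\tr F_t\le Ct^{-2-\lambda}.
\]
This proves \eqref{eq:trace} by duality. By \eqref{eq:moment}, $\varkappa(r)\le Cr^{\theta(1-\lambda)/2}$. The second assertion follows by applying \eqref{eq:trace} to each term of \eqref{eq:decomp}.
\end{proof}

\section{Dimension-free Schauder estimates}

In this section, ``smooth'' means that the function and all its derivatives are bounded. These bounds play only a qualitative role.

\begin{thm}\label{thm:schauder}
Let $a$ be a smooth symmetric matrix function on $G$ with $a\ge\eta I$, where $0<\eta\le1$, and let $\A=a:D^2$. Assume one of the following.
\begin{enumerate}
\item $G$ is $\mathbb R^n$ or a compact connected Lie group with a bi-invariant metric, and $[a]_{\theta,\HS}\le K$. In this case put $\|\cdot\|_*=\|\cdot\|_{\HS}$.
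\item $G$ is a Lie quotient of a group on which $L$ satisfies $(\mathrm{CK}\lambda)$, $0<\lambda/(1-\lambda)<\theta$, and $[a]_{\theta,\op}\le K$. In this case put $\|\cdot\|_*=\|\cdot\|_{\tr}$.
\end{enumerate}
Then every smooth function $u$ satisfies
\[
\sup\|D^2u\|_*+[D^2u]_{\theta,\HS}\le C\big(\|\A u\|_\theta+\|u\|_\infty\big).
\]
The constant $C$ depends only on $\theta$, $\eta$, $K$ and, in case \textup{(ii)}, on $L$.
\end{thm}

\begin{proof}
In both cases
\begin{equation}\label{eq:pair}
|(a(x)-a(y)):H|\le K\,d(x,y)^\theta\|H\|_* .
\end{equation}
Put $f(s,x)=u(x)-(1-s)\A u(x)$ for $0\le s\le1$. We normalize $u$ so that $\|u\|_\theta+\|\A u\|_\theta=1$, and then $\|f(s,\cdot)\|_\theta\le1$. It is enough to bound the left side of the estimate by a constant, since \eqref{eq:interp} then allows us to absorb $[u]_\theta$.

\textbf{Step 1: a family of parabolic problems.} For a continuous path $\gamma$ in $G$ and $0\le\varepsilon\le\eta/2$, let $v=v^{\gamma,\varepsilon}$ be the bounded solution of
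\begin{equation}\label{eq:family}
\partial_sv+\big(a(\gamma_sy)-\varepsilon I\big):D^2v=-f(s,\gamma_sy),\qquad v(1,\cdot)=0 .
\end{equation}
Then $|v|\le1$. For $\gamma\equiv e$ and $\varepsilon=0$, the solution is $(1-s)u$. Define
\[
Q(\varepsilon)=\sup_{\gamma,s,y}\|D^2v^{\gamma,\varepsilon}(s,y)\|_* .
\]
The data are smooth in $y$, uniformly in $\gamma$, and uniformly elliptic. So $Q$ is bounded on $[0,\eta/2]$, by a constant which for now may depend on everything.

Subtract the equations for two paths $\gamma$ and $\gamma'$. The difference $v^{\gamma,\varepsilon}-v^{\gamma',\varepsilon}$ solves \eqref{eq:family} for the path $\gamma'$, with $f(s,\gamma_s'y)$ replaced by
\[
f(s,\gamma_sy)-f(s,\gamma'_sy)+\big(a(\gamma_sy)-a(\gamma'_sy)\big):D^2v^{\gamma,\varepsilon}.
\]
The maximum principle, \eqref{eq:pair} and the invariance of $d$ give
\begin{equation}\label{eq:weak}
\big|v^{\gamma,\varepsilon}(s,y)-v^{\gamma',\varepsilon}(s,y)\big|\le\big(1+KQ(\varepsilon)\big)\int_s^1d(\gamma_r,\gamma'_r)^\theta\,dr .
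\end{equation}

\textbf{Step 2: conditioning.} Fix $\gamma$, $s$ and $\varepsilon<\varepsilon'\le\eta/2$, and put $\delta=\varepsilon'-\varepsilon$. Let $b_r=B_{2\delta(r-s)}$ for $r\ge s$. This process starts at $z$ and has generator $\delta\sum X_i^2$. Given $b$, let $Y$ be the diffusion started from $e$ at time $s$ with generator $(a(\gamma_rb_r\,\cdot)-\varepsilon'I):D^2$.

The fields $X_i$ are left-invariant and $\sum X_i^2$ is bi-invariant. By It\^o's formula, $b_rY_r$ is therefore the diffusion started at $z$ with generator $(a(\gamma_r\,\cdot)-\varepsilon I):D^2$. Consequently
\[
v^{\gamma,\varepsilon}(s,z)=\E\int_s^1f(r,\gamma_rb_rY_r)\,dr=\E_z\Phi(B),\qquad\text{where }\Phi(B)=v^{\gamma b,\varepsilon'}(s,e).
\]
By \eqref{eq:weak}, $\Phi\in\mathcal H_\theta(N)$ with $N=(1+KQ(\varepsilon'))/(2\delta)$.

\textbf{Step 3: iteration.} Apply Proposition \ref{prop:HS} in case (i), where we set $\beta=\theta/2$, and Proposition \ref{prop:trace} in case (ii). For all $m\ge0$,
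\[
Q(\varepsilon)\le C\big(\delta^{-1}r_m^\beta(1+Q(\varepsilon'))+r_m^{-2}\big).
\]
Take the least $m$ with $C\delta^{-1}r_m^\beta\le1/2$. For some exponent $p=p(\beta)>0$ we obtain
\begin{equation}\label{eq:iter}
Q(\varepsilon)\le\tfrac12Q(\varepsilon')+C(\varepsilon'-\varepsilon)^{-p}.
\end{equation}
Choose $q\in(0,1)$ with $q^{-p}=3/2$, and let $\varepsilon_j=\frac\eta2(1-q^j)$. Iterating \eqref{eq:iter} along this sequence, and using that $Q$ is bounded, gives $Q(0)+Q(\varepsilon_1)\le C$. The bound on $Q(0)$ controls $\|D^2u\|_*$. Step 2 with $\gamma\equiv e$, $s=0$, $\varepsilon=0$ and $\varepsilon'=\varepsilon_1$ now shows that
\begin{equation}\label{eq:repr}
u(z)=\E_z\Phi(B)\qquad\text{for some }\Phi\in\mathcal H_\theta(C).
\end{equation}
Proposition \ref{prop:HS} gives $[D^2u]_{\theta,\HS}\le C$.
\end{proof}

\section{Regularity of solutions}

We return to a general compact connected metrizable group $G$. A \emph{diffusion for} $\A$ is a continuous $G$-valued process $(x_t)$ such that $\phi(x_t)-\int_0^t\A\phi(x_s)\,ds$ is a martingale for every $\phi\in\mathcal B(G)$.

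\subsection{Classical solutions}

\begin{thm}\label{thm:main}
Assume $(\mathrm{CK}\lambda)$, with $0<\lambda/(1-\lambda)<\theta<1$. Let $a$ be a map from $G$ to the bounded symmetric operators on $\ell^2(I)$, with $a\ge\eta I$ for some $\eta>0$ and $[a]_{\theta,\op}\le K$. Let $\A=a:D^2$.
\begin{enumerate}
\item For every $\theta$-H\"older function $f$, the equation $u-\A u=f$ has a unique solution in $\mathcal C_L^2$. It satisfies
\[
\|u\|_\infty+\sup\|D^2u\|_{\tr}+[D^2u]_{\theta,\HS}\le C(L,\theta,\eta,K)\,\|f\|_\theta .
\]
\item For every initial distribution there is a diffusion for $\A$, and its law is unique. Its semigroup is Feller and has a unique invariant probability measure $\varrho$.
\item For $\theta$-H\"older $f$, the equation $\A u=f$ has a solution in $\mathcal C^2_L$ if and only if $\int f\,d\varrho=0$. The solution is unique up to a constant, and $[D^2u]_{\theta,\HS}<\infty$.
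\end{enumerate}
\end{thm}

\begin{proof}
(i) The maximum principle gives $\|u\|_\infty\le\|u-\A u\|_\infty$ on $\mathcal B(G)$, and hence on $\mathcal C^2_L$. This proves uniqueness.

For existence, normalize $\|f\|_\theta\le1$. Let $(\chi_n)$ be a nonnegative approximate identity in $\mathcal B(G)$, and put $a_n=\chi_n*a$ and $f_n=\chi_n*f$. These are smooth functions on some $G_{\alpha_n}$. They obey the same bounds as $a$ and $f$, and they converge to them uniformly, in operator norm for $a_n$. On functions of $G_{\alpha_n}$, the operator $\A_n=a_n:D^2$ involves only a finite block of $a_n$, and it is elliptic. Let $u_n$ be the smooth solution of $u_n-\A_nu_n=f_n$ on $G_{\alpha_n}$. Then $\|u_n\|_\infty\le1$, and Theorem \ref{thm:schauder}(ii) together with \eqref{eq:interp} gives
\begin{equation}\label{eq:unif}
\|u_n\|_\theta+\sup\|D^2u_n\|_{\tr}+[D^2u_n]_{\theta,\HS}\le C .
\end{equation}
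Since
\[
(1-\A_n)(u_n-u_{n'})=f_n-f_{n'}+(a_n-a_{n'}):D^2u_{n'},
\]
the sequence $(u_n)$ converges uniformly.

We claim that it converges in $\mathcal C^2_L$. By \eqref{eq:repr} and \eqref{eq:decomp},
\[
u_n=\sum_{k\ge0}P_{r_k}g_{n,k},\qquad\|g_{n,k}\|_\infty\le Cr_k^{1+\theta(1-\lambda)/2}.
\]
By \eqref{eq:bismut} and \eqref{eq:moment}, for $0<r,\tau\le1$,
\[
\|(I-P_\tau)P_rg\|_\infty\le C\min\big(1,r^{-1/2}\tau^{(1-\lambda)/2}\big)\|g\|_\infty .
\]
Split each $P_{r_k}$ into two halves and apply \eqref{eq:trace} to one of them. This gives
\[
\sup\|D^2(u_n-P_\tau u_n)\|_{\tr}\le C\sum_kr_k^\beta\min\big(1,r_k^{-1/2}\tau^{(1-\lambda)/2}\big).
\]
The right side does not depend on $n$ and tends to $0$ with $\tau$. For fixed $\tau$, \eqref{eq:trace} shows that $D^2P_\tau u_n$ converges uniformly in trace norm. With \eqref{eq:interp}, this proves the claim. The limit $u$ solves the equation and inherits \eqref{eq:unif}.

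(ii) and (iii). The operator $\A$ with domain $\mathcal B(G)$ satisfies the positive maximum principle and kills constants. By (i), the range of $1-\A$ is dense in $C(G)$, because H\"older functions are dense. Hence the closure of $\A$ generates a Feller semigroup, and its martingale problem is well posed \cite[Theorems 4.2.2 and 4.4.1]{EK}. The paths are continuous because $\A$ is local. An invariant probability measure $\varrho$ exists because $G$ is compact.

Suppose that $u\in\mathcal C^2_L$ and $\A u=0$. Start the diffusion in the closed set $F$ where $u$ is largest. Since $u(x_t)$ is a martingale, the diffusion stays in $F$. Its projection to $G_\alpha$ is an It\^o process with bounded, uniformly elliptic coefficients, so it enters any nonempty open set with positive probability \cite[Section I.8]{Bass}. Thus $\pi_\alpha F=G_\alpha$ for all $\alpha$. It follows that $F=G$ and $u$ is constant.

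The operator $R=(1-\A)^{-1}$ maps $\theta$-H\"older functions boundedly to Lipschitz functions, so it is compact on the H\"older space. The equation $\A u=f$ is equivalent to $(I-R)u=-Rf$. We have just seen that the kernel of $I-R$ consists of the constants. By the Fredholm alternative its range has codimension one. As $\int Rf\,d\varrho=\int f\,d\varrho$, the range is exactly the kernel of $\varrho$. This determines $\varrho$ and gives the solvability criterion. The bound on $D^2u$ follows from (i), since $u=R(u-f)$.
\end{proof}

\begin{remark}\label{rem:HS}
Suppose that $[a]_{\theta,\HS}<\infty$. Then existence and uniqueness of the diffusion hold for all $\theta,\lambda\in(0,1)$. Indeed, Theorem \ref{thm:schauder}(i) bounds $\|D^2u_n\|_{\HS}$. Therefore $(1-\A)u_n=f_n+(a_n-a):D^2u_n$ tends to $f$ uniformly, and $1-\A$ again has dense range.
\end{remark}

\subsection{Failure for small exponents}

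On $\mathbb T^\infty=(\mathbb R/2\pi\mathbb Z)^{\mathbb N}$, call $\{i:2^k\le i<2^{k+1}\}$ the $k$-th block. Fix $\lambda\in(0,1)$. Put $\kappa_k=2^{k/\lambda}$, and $X_i=\sqrt{\kappa_k}\,\partial_i$ for $i$ in block $k$. The product formula for the heat kernel shows that $L=-\sum X_i^2$ satisfies $(\mathrm{CK}\lambda)$. The square of the intrinsic distance is the sum of the squared distances in each coordinate, divided by the corresponding $\kappa_k$.

\begin{thm}\label{thm:counter}
Let $2<p\le\infty$ and $0<\theta<\lambda(1-2/p)$. There is a diagonal matrix function $a$ with $\frac12I\le a\le\frac32I$, which is $\theta$-H\"older for the Schatten norm of exponent $p$, such that $\A$ has two diffusions with different laws issued from every point.
\end{thm}

For $p=\infty$ this shows that Theorem \ref{thm:main} is false when $\theta<\lambda$. It also shows that no Schatten class larger than the Hilbert--Schmidt class can be used in Remark \ref{rem:HS}.

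\begin{proof}
Choose $b$ with $\theta/(2\lambda)+1/p<b<1/2$, and put $\varepsilon_k=2^{-1-bk}$. Let $m_k(x)$ be the mean of $\cos x_i$ over block $k$. Let $s_k(x)$ be the point of $[-1,1]$ nearest to $4m_{k+1}(x)/\varepsilon_{k+1}$. Define
\[
a_{ii}(x)=1-\varepsilon_ks_k(x)\cos x_i\qquad\text{for $i$ in block $k$.}
\]
The Lipschitz constant of $m_k$ is at most $2^{-k/2}\sqrt{\kappa_k}$. As $b<1/2$, those of $s_k$ and $\cos x_i$ are at most $C\sqrt{\kappa_k}$. Hence
\[
|a_{ii}(x)-a_{ii}(y)|\le C\varepsilon_k\kappa_k^{\theta/2}d(x,y)^\theta ,
\]
and the H\"older bound follows from the choice of $b$.

Fix a starting point, a sign $s=\pm1$ and an integer $n$. Replace $s_k$ by the constant $s$ for all $k\ge n$. The resulting stochastic differential equation has Lipschitz coefficients and can be solved block by block, from $n$ downwards. We show that the sign $s$ propagates down.

Let $g_k(t)=\cos t-\frac12s\varepsilon_k+\frac16s\varepsilon_k\cos2t$. A direct computation gives
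\[
\big|(1-s\varepsilon_k\cos t)g_k''(t)+g_k(t)\big|\le\varepsilon_k^2 .
\]
Let $\bar g_k(t)$ be the mean of $g_k$ over the coordinates of block $k$ at time $t$. Then $|\bar g_k|\le2$ and
\begin{equation}\label{eq:polar}
s\,m_k\ge\varepsilon_k/3-|\bar g_k| .
\end{equation}
The martingale part $M^k$ of $\bar g_k$ satisfies $d\langle M^k\rangle_t\le C\kappa_k2^{-k}dt$. Put $Z^k_t=\int_0^te^{-\kappa_k(t-r)}dM_r^k$. Apply the exponential martingale inequality to $M^k$ on consecutive intervals of length $1/\kappa_k$, and integrate by parts. This gives
\[
\mathbf P\Big(\sup_{t\le1}|Z^k_t|>\varepsilon_k/72\Big)\le C\kappa_k\exp(-c\,2^k\varepsilon_k^2).
\]
Put $\tau_k=\kappa_k^{-1}\log(72/\varepsilon_k)$. Choose $k_0$, independently of $n$ and $s$, so that $\varepsilon_{k_0}\le1/36$, $\sum_{k\ge k_0}\tau_k<1$, and the probabilities above sum over $k\ge k_0$ to at most $1/4$. We work outside the union of these events.

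Let $k\ge k_0$, and suppose that $s_k=s$ throughout $[t_0,1]$. By It\^o's formula and variation of constants, for $t\in[t_0+\tau_k,1]$,
\[
|\bar g_k(t)|\le2e^{-\kappa_k(t-t_0)}+\varepsilon_k^2+2\sup_{r\le1}|Z_r^k|\le\varepsilon_k/12 .
\]
By \eqref{eq:polar}, $s\,m_k\ge\varepsilon_k/4$ on $[t_0+\tau_k,1]$, so $s_{k-1}=s$ on that interval. Induction from $k=n$ down to $k=k_0$ yields
\[
\mathbf P\big(s\,m_{k_0}\ge\varepsilon_{k_0}/4\text{ at time }1\big)\ge3/4 .
\]
The laws of these processes are tight as $n\to\infty$, since each coordinate has a bounded diffusion coefficient. On any given element of $\mathcal B(\mathbb T^\infty)$, their generators coincide with $\A$ for large $n$. Every limit is thus a diffusion for $\A$. It satisfies the last inequality, because the event is closed. The two signs therefore give different laws.
\end{proof}

\section{Application to the stochastic heat equation}

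Let $\mathbb S=\mathbb R/\mathbb Z$. A \emph{weak solution} of
\begin{equation}\label{eq:SHE}
\partial_tZ=\partial_y^2Z+\sigma(Z)\dot W\qquad\text{on }[0,\infty)\times\mathbb S
\end{equation}
is a continuous $L^2(\mathbb S)$-valued process with the following property. For every trigonometric polynomial $\phi$, the process $\langle Z_t-Z_0,\phi\rangle-\int_0^t\langle Z_s,\phi''\rangle ds$ is a martingale with quadratic variation $\int_0^t\int_{\mathbb S}\sigma(Z_s)^2\phi^2\,dy\,ds$.

\begin{thm}\label{thm:SHE}
Let $\sigma:\mathbb R\to\mathbb R$ be H\"older continuous of some order $\theta>0$, with $0<\inf\sigma\le\sup\sigma<\infty$. Then any two weak solutions of \eqref{eq:SHE} with the same initial distribution have the same law.
\end{thm}

\begin{proof}
We may assume that $\theta<1$. We repeat the argument of Theorem \ref{thm:schauder}, measuring a Hessian by the supremum of its kernel on the diagonal. Constants do not depend on $n$ unless we say so.

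\textbf{Step 1: approximation.} Let $E_n\subset L^2(\mathbb S)$ be the space of real trigonometric polynomials of degree at most $n$. Let $\Pi$ be the orthogonal projection on $E_n$, let $\mathsf e_y=\Pi\delta_y$ be the Dirichlet kernel at $y$, and let $A=-\partial_y^2$. Fix an even function $\chi\in C_c^\infty(-1,1)$ equal to $1$ near $0$, and let $\Lambda$ be the Fourier multiplier $\chi(k/n)$.

For $0<s\le1$ put $\ell(s)=\max(\sqrt s,1/n)$. By Poisson summation, for every $j$,
\[
|\Lambda e^{-sA}\mathsf e_y|\le C_j\,\ell(s)^{-1}\big(1+\mathrm{dist}(\cdot,y)/\ell(s)\big)^{-j}.
\]
Writing $w(t)=|t|^\theta+|t|$, we therefore have
\begin{equation}\label{eq:kernel}
\|e^{-sA}\mathsf e_y\|_2^2\le\frac C{\ell(s)},\qquad\int_{\mathbb S}w\big(\tau\Lambda e^{-sA}\mathsf e_y\big)\le C\big(|\tau|^\theta\ell(s)^{1-\theta}+|\tau|\big)\quad(\tau\in\mathbb R).
\end{equation}

Let $c_n$ be smooth mollifications of $\frac12\sigma^2$ that converge to it uniformly. For $x\in E_n$, let $a(x)$ be the compression to $E_n$ of multiplication by $c_n(\Lambda x)$. Then $a\ge\eta I$ for some $\eta\in(0,1]$ independent of $n$. For a bilinear form $H$ on $E_n$ put $\|H\|_*=\sup_y|H(\mathsf e_y,\mathsf e_y)|$. Since $a(x):H=\int c_n(\Lambda x(y))H(\mathsf e_y,\mathsf e_y)\,dy$,
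\begin{equation}\label{eq:pairSHE}
|(a(x)-a(x')):H|\le C\|H\|_*\int_{\mathbb S}w\big(\Lambda(x-x')\big).
\end{equation}

Let $f(s,x)$ be the product of a continuous function of $s$ and a smooth compactly supported function of finitely many Fourier coefficients of $x$, with $|f|\le1$. Then $|f(s,x)-f(s,x')|\le C\int|x-x'|$. For a continuous path $\gamma$ in $E_n$ and $0\le\varepsilon\le\eta/2$, let $v=v^{\gamma,\varepsilon}$ be the bounded solution on $[0,1]\times E_n$ of
\[
\partial_sv+\big(a(\gamma_s+x)-\varepsilon I\big):D^2v-\langle Ax,Dv\rangle=-f\big(s,\Lambda(\gamma_s+x)\big),\qquad v(1,\cdot)=0 .
\]
Its first and second derivatives in $x$ are bounded, uniformly in $\gamma$ and $\varepsilon$, by constants depending on $n$. Let $Q(\varepsilon)=\sup_{\gamma,s,x}\|D^2v^{\gamma,\varepsilon}(s,x)\|_*$. We will show that $Q(0)\le C$.

\textbf{Step 2: conditioning.} Fix $\gamma$, a starting time $s_0$, and $\varepsilon<\varepsilon'=\varepsilon+\delta\le\eta/2$. Let $B$ solve $dB=-AB\,ds+\sqrt{2\delta}\,dW$ in $E_n$ with $B_0=z$, where $W$ is now a standard Brownian motion in $E_n$. As the drift is linear, Step 2 of Theorem \ref{thm:schauder} applies with addition in place of the group law. It gives
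\[
U(z):=v^{\gamma,\varepsilon}(s_0,z)=\E_z\Phi(B),\qquad\Phi(\omega)=v^{\gamma+\omega(\cdot-s_0),\,\varepsilon'}(s_0,0).
\]
We have $|\Phi|\le1$. By \eqref{eq:pairSHE} and the maximum principle, as in \eqref{eq:weak},
\begin{equation}\label{eq:weakSHE}
|\Phi(\omega)-\Phi(\omega')|\le N\int_0^\infty\!\!\int_{\mathbb S}w\big(\Lambda(\omega_s-\omega_s')\big)\,dy\,ds,\qquad N=C\big(1+Q(\varepsilon')\big).
\end{equation}

\textbf{Step 3: moving the weights.} Fix $y\in\mathbb S$ and put
\[
\xi_m=\frac1{\sqrt{2\delta}\,|J_m|}\int_{J_m}\langle e^{-sA}\mathsf e_y,dW_s\rangle,\qquad T_m=\E_z[\Phi(B)\,\xi_{m+1}\xi_m].
\]
The Cameron--Martin theorem gives the analogue of \eqref{eq:bismut2} for derivatives in the direction $\mathsf e_y$. The proof of Lemma \ref{lem:decomp} then applies, with constants that depend on $n$, $\delta$ and locally on $z$. It shows that $T_m\to D^2U(z)(\mathsf e_y,\mathsf e_y)$.

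Write $r=r_m$ and $\ell=\ell(r_m)$. By \eqref{eq:kernel}, the variances of $\xi_m$, $\xi_{m+1}$ and $\xi_{m+2}$ are at most $C/(\delta r\ell)$. In particular $|T_m|\le C\delta^{-1}r^{-3/2}$.

Let $\zeta=\xi_{m+1}-\xi_m$, with variance $\varsigma^2$, and let $\psi$ be as in Lemma \ref{lem:move}. Adding $\tau\psi(s)e^{-sA}\mathsf e_y$ to $B_s$ adds $\tau\dot\psi(s)e^{-sA}\mathsf e_y\,ds/\sqrt{2\delta}$ to $dW_s$. This increases $\zeta$ by $\tau\varsigma^2$ and leaves unchanged the part of $W$ that is independent of $\zeta$. By \eqref{eq:kernel} and \eqref{eq:weakSHE}, it changes $\Phi$ by at most $CNr(|\tau|^\theta\ell^{1-\theta}+|\tau|)$. The identity in \eqref{eq:cov} now gives
\[
\big|\E_z[\Phi\zeta\mid\mathcal G_m]\big|\le CNr\big(\varsigma^{1-\theta}\ell^{1-\theta}+1\big).
\]
The same bound holds with $m+1$ in place of $m$. Split $T_{m+1}-T_m$ into two terms as in Step 1 of Proposition \ref{prop:HS}. The remaining weight in each term contributes a factor $C(\delta r\ell)^{-1/2}$. Since $\ell\ge\sqrt r$, we obtain
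\[
|T_{m+1}-T_m|\le CN\delta^{-1}\Big(\big(r/\ell\big)^{\theta/2}+\big(r/\ell\big)^{1/2}\Big)\le CN\delta^{-1}r^{\theta/4}.
\]
Summing over scales, we find for every $m$
\[
Q(\varepsilon)\le C\delta^{-1}\big(r_m^{\theta/4}(1+Q(\varepsilon'))+r_m^{-3/2}\big).
\]
This implies an inequality of the form \eqref{eq:iter}, and the same iteration gives $Q(0)\le C$.

\textbf{Step 4: uniqueness.} Let $u_n=v^{0,0}$ and let $Z$ be any weak solution. The process $\Pi Z$ is a semimartingale with drift $-A\Pi Z$, and $\Lambda\Pi=\Lambda$. It\^o's formula for $u_n(s,\Pi Z_s)$ gives
\[
\Big|\E\int_0^1f(s,\Lambda Z_s)\,ds-\E\,u_n(0,\Pi Z_0)\Big|\le Q(0)\,\E\int_0^1\!\!\int_{\mathbb S}\big|\tfrac12\sigma(Z_s)^2-c_n(\Lambda Z_s)\big|\,dy\,ds .
\]
As $n\to\infty$, $\Lambda Z_s\to Z_s$ in $L^2(\mathbb S)$, so the right side tends to $0$ by bounded convergence. Thus $\E\int_0^1f(s,Z_s)\,ds$ depends only on the law of $Z_0$. Varying $f$ and using the continuity of the paths, we see that the law of $Z_t$ is determined for $t\le1$. Time translates of weak solutions are weak solutions, so the same holds for all $t$. Finally, uniqueness of the one-dimensional distributions for every initial law implies uniqueness in law \cite[Theorem 4.4.2]{EK}.
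\end{proof}

\end{document}
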